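\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sm}{\setminus}

\begin{document}

\title[Root closed uniform algebras]{Every root closed uniform algebra\\ on a metrizable space is trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46J10; Secondary 54F15}
\keywords{uniform algebra, square root, algebraically closed, root extension, metrizable space, locally connected continuum}

\begin{abstract}
We prove that if $A$ is a uniform algebra on a compact metrizable space $X$, and every function in $A$ has a square root in $A$, then $A=C(X)$. Thus on metrizable spaces local connectedness can be dropped from a 1966 theorem of Chirka, and Cole's nontrivial square-root closed algebras have no metrizable counterpart. The result holds for roots of any fixed order and extends to algebras without an identity. An example on the Cantor set shows that it fails for Banach function algebras.
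\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a problem left unsettled by two results from the 1960s: If $A$ is a uniform algebra on a compact metrizable space $X$, and every function in $A$ has a square root in $A$, must $A$ be $C(X)$? In 1966 E.~M.~Chirka~\cite{Chirka} showed that the answer is yes when $X$ is locally connected, whether or not $X$ is metrizable. Two years later Brian Cole~\cite{Cole}, in the course of refuting the peak point conjecture, showed that for arbitrary compact Hausdorff spaces the answer is no. Cole's construction adjoins square roots in uncountably many stages. It has a countable version that produces a metrizable space, but that version supplies square roots only for a dense set of functions. We will show that the answer to the question is yes.

Both results were developed further by M.~I.~Karahanjan~\cite{Karahanjan}, who treated more general equations on locally connected spaces and constructed nontrivial algebraically closed uniform algebras. Thomas Dawson's survey~\cite{Dawson} describes this and related work. The triviality theorems of this kind that are known to us all assume local connectedness. For the algebra $C(X)$ itself, on the other hand, the metrizable case is fully understood. Roger Countryman~\cite{Countryman} characterized the first countable compact spaces $X$ for which $C(X)$ is algebraically closed, and Dai Honma and Takeshi Miura~\cite{HM} showed that on such spaces it is enough to have roots of one fixed order. See also \cite{HatoriMiura, MN}.

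Let $k\geq2$ be an integer. We call an algebra $B$ \emph{$k$-th root closed} if for each $f\in B$ there is a $g\in B$ with $g^k=f$. The answer to the opening question is contained in the following theorem.

\begin{theorem}\label{main}
Let $A$ be a uniform algebra on a compact metrizable space $X$. If $A$ is $k$-th root closed for some $k\geq2$, then $A=C(X)$.
\end{theorem}

By Cole's two constructions, metrizability cannot be omitted, and it is not enough for a dense set of functions to have roots. In the second respect Theorem~\ref{main} differs from Chirka's theorem, for which dense squares suffice \cite[Theorem~13.15 and Lemma~13.16]{Stout}.

We will deduce Theorem~\ref{main} from a result in which the algebra need not contain the constants or separate points.

\begin{theorem}\label{nonunital}
Let $X$ be a compact Hausdorff space, and let $B$ be a separable closed subalgebra of $C(X)$. If $B$ is $k$-th root closed for some $k\geq2$, then $B$ is closed under complex conjugation.
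\end{theorem}

Together with the known results about $C(X)$, Theorem~\ref{main} gives a complete description of the root closed uniform algebras on metrizable spaces. The topological terms are defined in Section~\ref{prelim}.

\begin{corollary}\label{classification}
For a uniform algebra $A$ on a compact metrizable space $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] $A$ is $k$-th root closed for some $k\geq2$.
\item[(b)] $A$ is algebraically closed.
\item[(c)] $A=C(X)$, and $X$ is hereditarily unicoherent and almost locally connected.
\end{enumerate}
\end{corollary}

Root closed ideals are used to eliminate unbounded point derivations. An example of Garth Dales and Joel Feinstein, presented in \cite[Theorem~1.2]{GI}, has a nontrivial Gleason part but no nonzero point derivations. It is obtained from an algebra in which every function vanishing on a certain finite set is a square. Swarup Ghosh and Alexander Izzo~\cite{GI} ask whether such an example can be made metrizable. We do not decide their question, but the next result shows that this method cannot give a metrizable example.

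\begin{corollary}\label{ideals}
Let $A$ be a uniform algebra on a compact metrizable space $X$, let $E$ be a finite subset of $X$, and let $k\geq2$. If every function in $A$ that vanishes on $E$ has a $k$-th root in $A$, then $A=C(X)$.
\end{corollary}

The square root theorem of Yitzhak Katznelson~\cite{Katznelson}, which concerns self-adjoint algebras, does not require the norm to be the supremum norm. One might therefore expect Theorem~\ref{main} to hold for separable Banach function algebras. It does not.

\begin{theorem}\label{example}
For each $k\geq2$ there is a separable, natural, $k$-th root closed Banach function algebra $A$ on a Cantor set $X$ such that $A\neq C(X)$.
\end{theorem}

The proof of Theorem~\ref{nonunital} has four steps. We first show that functions without zeros are dense. We then show that there are enough zero divisors to separate points. Next we show that continua in the maximal ideal space are locally connected, away from the point at which $B$ vanishes. Finally we use roots of high order to split an annihilating measure. The second and third steps are category arguments. Both rest on one observation: if the choice of a $k$-th root is unstable at $f$, then it is unstable at every $k$-th root of $f$.

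The idea of obtaining zero divisors from two roots of one function, and then passing to roots of high order, goes back to the proof of Chirka's theorem. The sequences of continua in the third step are the obstruction that Countryman found for $C(X)$. The use of an extreme annihilating measure is due to Louis de Branges~\cite{deBranges}.

Separability is essential to our first two steps, so Countryman's theorem suggests a further question that we leave unanswered.

\begin{question}
Does Theorem~\ref{main} remain true for first countable compact Hausdorff spaces?
\end{question}

Section~\ref{prelim} fixes notation and lists the known results that we use. Sections~\ref{zero-free}, \ref{zero-divisors}, and~\ref{continua} carry out the first three steps. Section~\ref{proofs} contains the proofs of Theorems~\ref{main} and~\ref{nonunital} and their corollaries. Theorem~\ref{example} is proved in Section~\ref{cantor}.

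\section{Preliminaries}\label{prelim}

All compact spaces are Hausdorff, all algebras are complex, and $\N=\{1,2,\ldots\}$. For a compact space $X$, the supremum norm on $C(X)$ is written $\|\cdot\|_\infty$.

A \emph{Banach function algebra} on $X$ is a point separating subalgebra $A$ of $C(X)$ that contains the constants and is a Banach algebra in some norm. It is a \emph{uniform algebra} if that norm is the supremum norm. It is \emph{trivial} if $A=C(X)$, and \emph{natural} if each of its characters is evaluation at a point of $X$. It is \emph{algebraically closed} if every monic polynomial of positive degree over $A$ has a root in $A$. Any prescribed values on a finite subset of $X$ are taken by some function in $A$.

We will use Shilov's idempotent theorem: if $F$ is an open and closed subset of the maximal ideal space of a commutative unital Banach algebra, then the characteristic function $\chi_F$ is the Gelfand transform of an element of the algebra. For this and other standard facts see~\cite{Stout}.

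From descriptive set theory we need the following \cite[Theorem~21.6 and Proposition~8.26]{Kechris}. Let $P$ and $Q$ be complete separable metric spaces, and let $E$ be the projection to $P$ of a closed subset of $P\times Q$. Then $E$ has the Baire property. In particular, $E$ is either meager or comeager in some nonempty open set.

A \emph{continuum} is a nonempty compact connected metric space. Every sequence of continua in a compact metric space has a subsequence converging in the Hausdorff metric to a continuum. The boundary bumping theorem states that if $E$ is a nonempty proper closed subset of a continuum $Y$, then every component of $E$ meets the boundary of $E$ in $Y$. See \cite[Chapters~IV and~V]{Nadler}.

A compact metrizable space is \emph{hereditarily unicoherent} if any two continua in it have connected (possibly empty) intersection. It is \emph{almost locally connected} if it contains no sequence of pairwise disjoint continua $C_n$, each open in the closure of their union, with points $x_n,y_n\in C_n$ converging to two distinct limits. The next result is needed only for Corollary~\ref{classification}.

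\begin{theorem}[Countryman~\cite{Countryman}, Honma and Miura~\cite{HM}]\label{known}
Let $X$ be a compact metrizable space, and let $k\geq2$. The following are equivalent: $C(X)$ is $k$-th root closed; $C(X)$ is algebraically closed; $X$ is hereditarily unicoherent and almost locally connected.
\end{theorem}

From now on an integer $k\geq2$ is fixed, and $\mu_k$ denotes the group of $k$-th roots of unity. We make repeated use of the identity
\begin{equation}\label{identity}
a^k-b^k=\prod_{\omega\in\mu_k}(a-\omega b).
\end{equation}
For nonzero complex numbers $z$ and $w$, let $d(z,w)=|\operatorname{Arg}(z/w)|\in[0,\pi]$ be the angle between them. This is a continuous pseudometric on $\C\sm\{0\}$, and $d(\zeta z,\zeta w)=d(z,w)$ for $\zeta\neq0$. Distinct $k$-th roots of a nonzero number are at distance at least $2\pi/k$.

Theorem~\ref{nonunital} will be reduced to the following situation, which is assumed from here to the end of Section~\ref{continua}.
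\begin{enumerate}
\item[(H)] $A$ is a natural uniform algebra on a compact metric space $X$, the point $x_0$ lies in $X$, and the ideal $B=\{f\in A:f(x_0)=0\}$ is $k$-th root closed.
\end{enumerate}
Note that $B$ is a separable Banach space. We set $\Omega=X\sm\{x_0\}$. For distinct points $x,y\in\Omega$ we set
\[
S(x,y)=\{f\in B:f(x)\neq0\text{ and }f(y)\neq0\}.
\]
This set is open in $B$ and closed under multiplication.

\begin{lemma}\label{monodromy}
There is no continuous function $\tau:S(x,y)\to\C$ such that $\tau(f)^k=f(x)/f(y)$ for all $f\in S(x,y)$.
\end{lemma}

\begin{proof}
Choose $a,b\in B$ with $a(x)=b(y)=1$ and $a(y)=b(x)=0$. If $\tau$ existed, then $z\mapsto\tau(za+b)$ would be a continuous $k$-th root of $z$ on the unit circle.
\end{proof}

The second lemma is what allows instability to pass from a function to its roots.

\begin{lemma}\label{factor}
Let $g\in B$, and let $(f_m)$ be a sequence in $B$ converging to $g^k$. Then there is a sequence $(c_m)$ in $B$ converging to $0$ such that
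\[
f_m=\prod_{\omega\in\mu_k}(g-\omega c_m)\qquad\text{for all }m.
\]
\end{lemma}

\begin{proof}
Choose $c_m\in B$ with $c_m^k=g^k-f_m$. Then $\|c_m\|_\infty=\|g^k-f_m\|_\infty^{1/k}\to0$, and \eqref{identity} gives the factorization.
\end{proof}

\section{Obtaining functions without zeros}\label{zero-free}

In this section we show that separability forces $B$ to contain many functions with no zeros in $\Omega$.

\begin{lemma}\label{zeros}
For each $h\in B$, the functions in $B$ that vanish only at zeros of $h$ are dense in $B$.
\end{lemma}

\begin{proof}
Let $f\in B$ and $\varepsilon>0$. For each $\lambda\in(0,\varepsilon)$ choose $g_\lambda\in B$ with $g_\lambda^k=f-\lambda h$. The index set is uncountable and $B$ is separable, so there are a number $\lambda$ and numbers $\lambda_n\neq\lambda$ such that $g_{\lambda_n}\to g_\lambda$. By \eqref{identity},
\[
\prod_{\omega\in\mu_k}(g_\lambda-\omega g_{\lambda_n})=(\lambda_n-\lambda)h.
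\]
Fix $\omega\in\mu_k\sm\{1\}$, and set $u_n=(g_\lambda-\omega g_{\lambda_n})/(1-\omega)$. Then $u_n$ vanishes only at zeros of $h$, and $u_n\to g_\lambda$. Hence $u_n^k$ vanishes only at zeros of $h$, and $u_n^k\to f-\lambda h$. Since $\varepsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{corollary}\label{dense}
The set $G$ of functions in $B$ with no zeros in $\Omega$ is dense in $B$.
\end{corollary}

\begin{proof}
Each point of $\Omega$ has a compact neighborhood on which some function in $B$ has no zeros. Countably many such neighborhoods $K_1,K_2,\ldots$ cover $\Omega$. The functions in $B$ with no zeros on $K_n$ form an open set, and this set is dense by Lemma~\ref{zeros}. Now apply the Baire category theorem.
\end{proof}

\section{Separating points by zero divisors}\label{zero-divisors}

The purpose of this section is to prove the following result and to deduce that $A$ separates disjoint compact subsets of $\Omega$.

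\begin{proposition}\label{divisors}
For any two distinct points $x,y\in\Omega$ there are functions $p,q\in B$ such that $pq=0$, $p(x)\neq0$, and $q(y)\neq0$.
\end{proposition}

\begin{proof}
Assume that there are no such functions, and write $S=S(x,y)$.

Suppose that $f\in S$ and that $g,h\in B$ satisfy $g^k=h^k=f$. Then $g(x)=\alpha h(x)$ and $g(y)=\beta h(y)$ for some $\alpha,\beta\in\mu_k$. If $\alpha\neq\beta$, then by \eqref{identity} the functions
\[
p=\prod_{\omega\in\mu_k\sm\{\alpha\}}(g-\omega h),\qquad q=g-\alpha h
\]
contradict our assumption. Thus $\alpha=\beta$. We can therefore define $\sigma:S\to\C\sm\{0\}$ by
\[
\sigma(f)=g(x)/g(y),\qquad\text{where $g\in B$ and $g^k=f$.}
\]
The function $\sigma$ is multiplicative, and $\sigma(f)^k=f(x)/f(y)$.

By Lemma~\ref{monodromy}, $\sigma$ is discontinuous at some $b_0\in S$. If $\sigma$ is continuous at $g\in S$, then it is continuous at $g^k$. Indeed, if $f_m\to g^k$ in $S$, then Lemma~\ref{factor} gives
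\[
\sigma(f_m)=\prod_{\omega\in\mu_k}\sigma(g-\omega c_m)\longrightarrow\sigma(g)^k=\sigma(g^k).
\]
Choose $b_1,b_2,\ldots\in B$ with $b_n^k=b_{n-1}$. It follows that $\sigma$ is discontinuous at every $b_n$. Since $\sigma^k$ is continuous, there is for each $n$ a sequence tending to $b_n$ along which $\sigma$ tends to $\omega\sigma(b_n)$ for some $\omega\in\mu_k\sm\{1\}$.

We now choose functions $b_n'\in S$ inductively. Write
\[
a_n(0)=b_n^{k-1},\qquad a_n(1)=b_n^{k-2}b_n',
\]
and set $M_0=1$ and $M_n=M_{n-1}\max\{1,\|a_n(0)\|_\infty,\|a_n(1)\|_\infty\}$. By the preceding paragraph, $b_n'$ can be chosen so that
\begin{enumerate}
\item[(i)] $d(\sigma(b_n'),\sigma(b_n))>\pi/k$,
\item[(ii)] $M_{n-1}\|b_n\|_\infty^{k-1}\|b_n'-b_n\|_\infty<2^{-n}$, and
\item[(iii)] $|b_n'(z)/b_n(z)-1|<2^{-n}$ for $z\in\{x,y\}$.
\end{enumerate}

Let $P=\{0,1\}^{\N}$. For $s\in P$ and $0\leq m\leq n$, set
\[
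R_{m,n}(s)=a_{m+1}(s_{m+1})\cdots a_n(s_n)\,b_n,
\]
with $R_{m,m}(s)=b_m$. Because $a_n(0)b_n=b_{n-1}$, we have for $n>m$ that
\[
R_{m,n}(s)-R_{m,n-1}(s)=s_n\Bigl(\prod_{m<j<n}a_j(s_j)\Bigr)b_n^{k-1}(b_n'-b_n).
\]
By (ii) this difference has norm less than $2^{-n}$. So as $n\to\infty$ the maps $R_{m,n}$ converge uniformly on $P$ to a continuous map $R_m:P\to B$. For $z\in\{x,y\}$,
\[
R_m(s)(z)=b_m(z)\prod_{n>m}\bigl(b_n'(z)/b_n(z)\bigr)^{s_n},
\]
which is nonzero by (iii). Thus $R_m$ takes its values in $S$. Moreover,
\[
R_0(s)=a_1(s_1)\cdots a_m(s_m)R_m(s),
\]
and $R_m(s)$ does not depend on $s_1,\ldots,s_m$. If $s$ and $t$ differ in the $m$-th coordinate and in no other, then by multiplicativity
\[
\sigma(R_0(s))/\sigma(R_0(t))=\bigl(\sigma(b_m')/\sigma(b_m)\bigr)^{\pm1}.
\]
Hence by (i), whenever $s$ and $t$ differ in exactly one coordinate,
\begin{equation}\label{flip}
d\bigl(\sigma(R_0(s)),\sigma(R_0(t))\bigr)>\pi/k.
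\end{equation}

We finish with the classical argument that a parity function on $P$ cannot have the Baire property. Cover $\C$ by closed sectors $J_1,\ldots,J_{2k}$ with vertex $0$ and opening $\pi/k$. The set $E_i=\{s\in P:\sigma(R_0(s))\in J_i\}$ is the projection to $P$ of the closed set
\[
\{(s,g)\in P\times B:\ g^k=R_0(s)\text{ and }g(x)\overline{g(y)}\in J_i\}.
\]
So each $E_i$ has the Baire property. These sets cover $P$, and hence some $E_i$ is comeager in a cylinder $W$ obtained by fixing the first $N$ coordinates. Changing coordinate $N+1$ defines a homeomorphism $\varphi$ of $W$. The sets $E_i\cap W$ and $\varphi^{-1}(E_i\cap W)$ are both comeager in $W$, so they have a point $s$ in common. Then $s$ and $\varphi(s)$ both lie in $E_i$, contrary to~\eqref{flip}.
\end{proof}

\begin{corollary}\label{normal}
If $C$ and $D$ are disjoint nonempty compact subsets of $\Omega$, then there is an $h\in A$ with $h=0$ on $C$ and $h=1$ on $D$.
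\end{corollary}

\begin{proof}
For a nonempty compact set $K\subset\Omega$, let $I(K)$ be the ideal of functions in $A$ that vanish on $K$. We claim that the common zero set $Z$ of $I(K)$ is $K$.

Let $x\in\Omega\sm K$. For each $y\in K$, Proposition~\ref{divisors} gives a function in $B$ that is nonzero at $x$ and vanishes near $y$. A finite product of these functions lies in $I(K)$ and is nonzero at $x$. Thus $Z$ is either $K$ or $K\cup\{x_0\}$. Since $A$ is natural, $Z$ is the maximal ideal space of $A/I(K)$. If $x_0$ belonged to $Z$, it would be isolated in $Z$. Shilov's idempotent theorem would then give a function in $A$ equal to $0$ on $K$ and to $1$ at $x_0$, which is impossible for $x_0\in Z$. This proves the claim.

It follows that $I(C)+I(D)$ lies in no maximal ideal. Hence $1=h+h'$ for some $h\in I(C)$ and $h'\in I(D)$.
\end{proof}

\section{Continua in the maximal ideal space}\label{continua}

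In this section we show that continua in $X$ are locally connected away from $x_0$. When $A=C(X)$, one can write down a function whose roots behave incompatibly along a convergent sequence of continua. In our setting such a function has to be found by a category argument.

\begin{proposition}\label{no-convergence}
Let $C,C_1,C_2,\ldots$ be continua in $\Omega$ with $C_n\cap C=\varnothing$ for all $n$. Suppose that $x_n,y_n\in C_n$, that $x_n\to x\in C$, and that $y_n\to y\in C$. Then $x=y$.
\end{proposition}

\begin{proof}
Assume that $x\neq y$, and write $S=S(x,y)$. Let $V$ be the set of functions in $B$ with no zeros on $C$, and let $V_n$ be the set of those with no zeros on $C_n$. These sets are open, and they contain the dense set $G$ of Corollary~\ref{dense}. Also $V\subset S$. With $g$ denoting any $k$-th root of $f$ in $B$, define
\[
\sigma(f)=\frac{g(x)}{g(y)}\quad(f\in V),\qquad
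\sigma_n(f)=\frac{g(x_n)}{g(y_n)}\quad(f\in V_n).
\]
On a connected set, two continuous $k$-th roots of a function without zeros differ by a constant factor. Hence $\sigma$ is well defined and multiplicative, and $\sigma(f)$ can be computed from any continuous $k$-th root of $f|C$. In particular $\sigma(f)$ depends only on $f|C$. If $f'$ is near $f=g^k\in V$, then $g\cdot(f'/f)^{1/k}$, with the principal branch, is a continuous $k$-th root of $f'$ on $C$. So $\sigma$ is continuous on $V$. In the same way, $\sigma_n$ is well defined, multiplicative, and continuous on $V_n$. Since the functions in $B$ are continuous,
\begin{equation}\label{limit}
\sigma_n(u)\longrightarrow\sigma(u)\qquad\text{for every }u\in G.
\end{equation}

Let $\Gamma$ be the set of all $f\in S$ such that every neighborhood of $f$ contains functions $u,v\in V$ with $d(\sigma(u),\sigma(v))>\pi/k$. As $\sigma$ is continuous on the open set $V$, these functions $u$ and $v$ can be taken in $G$. The set $\Gamma$ is relatively closed in the open set $S$, so it is a Baire space.

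For $f\in S$, the values $\sigma(u)$ stay bounded as $u\to f$ through $V$, and each of their cluster values is a $k$-th root of $f(x)/f(y)$. Distinct roots are at distance at least $2\pi/k$. Therefore $f\notin\Gamma$ if and only if $\sigma(u)$ has a limit as $u\to f$ through $V$. We establish five properties of $\Gamma$.

\smallskip
(a) \emph{The set $\Gamma$ is nonempty.} Otherwise $\sigma$ would have a limit at each point of $S$. It would then extend continuously from the dense subset $V$ to $S$, contrary to Lemma~\ref{monodromy}.

\smallskip
(b) \emph{If $f\in\Gamma$ and $w\in S$, then $fw\in\Gamma$.} Take $u,v\in V$ near $f$ with $d(\sigma(u),\sigma(v))>\pi/k$, and take $w'\in V$ near $w$. Then $uw'$ and $vw'$ are near $fw$, and $d(\sigma(uw'),\sigma(vw'))=d(\sigma(u),\sigma(v))$.

\smallskip
(c) \emph{If $g\in B$ and $g^k\in\Gamma$, then $g\in\Gamma$.} Certainly $g\in S$. Suppose that $\sigma$ has a limit $z$ at $g$. Let $(f_m)$ be any sequence in $V$ converging to $g^k$. The factors $g-\omega c_m$ given by Lemma~\ref{factor} lie in $V$, because their product does, and they converge to $g$. So $\sigma(f_m)\to z^k$. Thus $\sigma$ has a limit at $g^k$, a contradiction.

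\smallskip
(d) \emph{For each $n$, the set $\Gamma\cap V_n$ is dense in $\Gamma$.} By Corollary~\ref{normal} there is an $h\in A$ with $h=0$ on $C$ and $h=1$ on $C_n$. Let $f\in\Gamma$ and $u\in G$, and set $f'=f+h(u-f)$. Translation by a function in $B$ that vanishes on $C$ preserves $S$, $V$, and $\sigma$. Hence $f'\in\Gamma$. On $C_n$ we have $f'=u$, so $f'\in V_n$. Finally, $f'\to f$ as $u\to f$.

\smallskip
(e) \emph{Let $O$ be a nonempty relatively open subset of $\Gamma$, and let $N\in\N$. Then there are $n\geq N$ and $f_1,f_2\in O\cap V_n$ with $d(\sigma_n(f_1),\sigma_n(f_2))>\pi/k$.} Choose $g\in B$ with $g^k\in O$. By (c), $g\in\Gamma$. Choose an open neighborhood $W\subset S$ of $g$ such that, for $w_1,w_2\in W$, the product $w_1^{k-1}w_2$ lies in $O$ whenever it lies in $\Gamma$. There are $u,v\in G\cap W$ with $d(\sigma(u),\sigma(v))>\pi/k$. By \eqref{limit}, there is an $n\geq N$ with $d(\sigma_n(u),\sigma_n(v))>\pi/k$. By (d), there is a $w\in\Gamma\cap V_n\cap W$. Set
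\[
f_1=w^{k-1}u,\qquad f_2=w^{k-1}v.
\]
These functions lie in $\Gamma$ by (b), and hence in $O$. They also lie in $V_n$, and $\sigma_n(f_1)/\sigma_n(f_2)=\sigma_n(u)/\sigma_n(v)$. This proves (e).

\smallskip
For $N\in\N$, let
\[
O_N=\bigcup_{m,n\geq N}\Bigl\{f\in\Gamma\cap V_m\cap V_n:\ d(\sigma_m(f),\sigma_n(f))>\frac{\pi}{4k}\Bigr\}.
\]
This set is relatively open in $\Gamma$. To see that it is dense, let $O$ be a nonempty relatively open subset of $\Gamma$. By (d) and the continuity of $\sigma_N$, we can shrink $O$ so that $O\subset V_N$ and, for some fixed $z\neq0$,
\[
d(\sigma_N(f),z)<\frac{\pi}{4k}\qquad\text{for all }f\in O.
\]
Take $n$, $f_1$, and $f_2$ as in (e). For at least one $i$ we have $d(\sigma_n(f_i),z)>\pi/(2k)$, and then $f_i\in O\cap O_N$.

By (a) and the Baire category theorem, there is a function $f$ that lies in every $O_N$. Let $g\in B$ satisfy $g^k=f$. Since $f\in S$, the quotients $g(x_n)/g(y_n)$ are defined for large $n$ and converge to the nonzero number $g(x)/g(y)$. Hence $f\notin O_N$ for large $N$, a contradiction.
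\end{proof}

\begin{corollary}\label{locally-connected}
If $Y$ is a continuum in $X$, then $Y\sm\{x_0\}$ is locally connected.
\end{corollary}

\begin{proof}
Suppose not. Then some relatively open subset $U$ of $Y\sm\{x_0\}$ has a component $Q$ that is not open. Choose $x\in Q$ and $x_n\in U\sm Q$ with $x_n\to x$. Let $\rho$ be the metric on $X$, and choose $r>0$ so small that $E=\{z\in Y:\rho(z,x)\leq r\}$ is contained in $U$ and is not all of $Y$. We may assume that every $x_n$ lies in $E$.

Let $C_n$ be the component of $E$ containing $x_n$. By the boundary bumping theorem there is a $y_n\in C_n$ with $\rho(y_n,x)=r$. After passing to a subsequence, $y_n$ converges to a point $y\neq x$, and $C_n$ converges to a continuum $C\subset E$ containing $x$ and $y$. Now $C\subset Q$, whereas $C_n\cap Q=\varnothing$ because $x_n\notin Q$. This contradicts Proposition~\ref{no-convergence}.
\end{proof}

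\section{Triviality of root closed algebras}\label{proofs}

We can now prove Theorems~\ref{main} and~\ref{nonunital} and their corollaries. The remaining step is the following.

\begin{proposition}\label{trivial}
Under hypothesis {\rm(H)}, $A=C(X)$.
\end{proposition}

\begin{proof}
Let $A^\perp$ be the space of complex Borel measures on $X$ that annihilate $A$, and assume that $A^\perp\neq\{0\}$. By the Krein--Milman theorem, the closed unit ball of $A^\perp$ has an extreme point $\nu$, and $\|\nu\|=1$. For every Borel set $F$,
\begin{equation}\label{extreme}
\chi_F\nu\in A^\perp\quad\text{implies}\quad|\nu|(F)\in\{0,1\}.
\end{equation}
Indeed, if $0<t=|\nu|(F)<1$, then $\nu$ is a proper convex combination of the distinct unit vectors $\chi_F\nu/t$ and $\chi_{X\sm F}\nu/(1-t)$ of $A^\perp$.

If $F$ is open and closed, then $\chi_F\in A$ by Shilov's idempotent theorem, so $\chi_F\nu\in A^\perp$. By \eqref{extreme}, no such set separates two points of the support of $\nu$. The support is therefore contained in one component $Y$ of $X$. The support is infinite, since $A$ interpolates on finite sets, so it contains distinct points $x,y\in\Omega$. By Proposition~\ref{divisors} there is a $p\in B$ with $\|p\|_\infty\leq1$ that is nonzero at $x$ and vanishes near $y$. Set
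\[
U=\{z\in Y:p(z)\neq0\}.
\]
Then $0<|\nu|(U)<1$. We will contradict \eqref{extreme} by showing that $\chi_U\nu\in A^\perp$.

The set $U$ is open in $Y\sm\{x_0\}$, so it is locally connected by Corollary~\ref{locally-connected}. Hence $U$ is the union of a sequence of connected, relatively open sets $W_1,W_2,\ldots$ such that $p$ has a continuous logarithm $\ell_i$ on $W_i$.

Fix $m\in\N$. By Dirichlet's theorem on simultaneous approximation, there is an integer $Q_m$ with the following property: for any unimodular numbers $\zeta_1,\ldots,\zeta_m$ there is an integer $j$ with $1\leq j\leq Q_m$ and $|\zeta_i^j-1|<1/m$ for all $i\leq m$. Let $N\geq mQ_m$ be a power of $k$, and choose $g\in B$ with $g^N=p$. Since $W_i$ is connected, $g=\zeta_i\exp(\ell_i/N)$ on $W_i$ for some root of unity $\zeta_i$. Choose $j$ as above for $\zeta_1,\ldots,\zeta_m$, and set $h_m=g^j$.

Then $h_m\in B$, $\|h_m\|_\infty\leq1$, and $h_m=0$ on $Y\sm U$. For $i\leq m$ we have on $W_i$ that
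\[
h_m=\zeta_i^j\exp\Bigl(\frac jN\,\ell_i\Bigr),\qquad
|\zeta_i^j-1|<\frac1m,\qquad 0<\frac jN\leq\frac1m.
\]
Thus $h_m\to\chi_U$ pointwise on $Y$. By dominated convergence, for every $f\in A$,
\[
\int_U f\,d\nu=\lim_{m\to\infty}\int fh_m\,d\nu=0.
\]
So $\chi_U\nu\in A^\perp$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonunital}]
Adjoin an isolated point $x_0$ to $X$, and extend each function in $B$ by giving it the value $0$ at $x_0$. Then $A=B+\C1$ is a separable closed unital subalgebra of $C(X\cup\{x_0\})$. Its maximal ideal space $M$ is metrizable, and the Gelfand transform identifies $A$ isometrically with a natural uniform algebra on $M$. Under this identification $B$ is the ideal of functions vanishing at $x_0$. Thus (H) holds on $M$, and $A=C(M)$ by Proposition~\ref{trivial}.

Given $f\in B$, there is therefore a $g\in B$ whose Gelfand transform is the complex conjugate of that of $f$. Evaluation at each point of $X$ is a character of $A$, so $g=\overline f$ on $X$.
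\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $X$ is metrizable, $A$ is separable. Apply Theorem~\ref{nonunital} and the Stone--Weierstrass theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classification}]
Clearly (b) implies (a). Theorems~\ref{main} and~\ref{known} show that (a) implies (c), and Theorem~\ref{known} shows that (c) implies~(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ideals}]
Let $B$ be the ideal of functions in $A$ that vanish on $E$. A root of such a function also vanishes on $E$, so $B$ is $k$-th root closed. By Theorem~\ref{nonunital} it is closed under conjugation. It separates the points of $X\sm E$ and has no common zero there. By the Stone--Weierstrass theorem, $B$ contains every continuous function that vanishes on $E$. Since $A$ interpolates on $E$, we conclude that $A=C(X)$.
\end{proof}

\section{A root closed Banach function algebra on the Cantor set}\label{cantor}

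This section is devoted to Theorem~\ref{example}. We first renorm the continuous functions on a Cantor set so that roots have controlled norm while some idempotent has large norm. We then take a direct sum of these algebras. The renorming combines the extension norm of Richard Arens and Kenneth Hoffman~\cite{AH} with Cole's averaging over fibers.

We begin with an elementary perturbation lemma.

\begin{lemma}\label{perturb}
Let $Y$ be a Cantor set, let $f,g_0\in C(Y)$, and suppose that $\|f-g_0^k\|_\infty<\delta^k$ for some $\delta>0$. Then there is a $g\in C(Y)$ with $g^k=f$ and $\|g-g_0\|_\infty<\delta$.
\end{lemma}

\begin{proof}
The set where $f\neq0$ is a countable disjoint union of open and closed subsets of $Y$ on each of which $f$ has a continuous $k$-th root. Combining these roots, and using the value $0$ on the zero set of $f$, we obtain $r\in C(Y)$ with $r^k=f$. By \eqref{identity}, the open sets $\{|g_0-\omega r|<\delta\}$, for $\omega\in\mu_k$, cover $Y$. Refine this cover to a finite partition into open and closed sets, and on each piece let $g$ be the corresponding function $\omega r$.
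\end{proof}

\begin{lemma}\label{renorm}
Let $Y$ be a Cantor set, and let $L\geq1$. There is an algebra norm $\|\cdot\|$ on $C(Y)$ with $\|1\|=1$ such that
\begin{enumerate}
\item[(a)] $\|f\|_\infty\leq\|f\|\leq L\|f\|_\infty$ for all $f\in C(Y)$,
\item[(b)] some idempotent has norm at least $L/2$, and
\item[(c)] each $f\in C(Y)$ has a $k$-th root $g\in C(Y)$ with $\|g\|^k\leq2\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $Y=\{0,1\}\times\mu_k^{\N}$. For $n\geq0$ let $Y_n=\{0,1\}\times\mu_k^n$, and regard $C(Y_n)$ as a subalgebra of $C(Y)$. These subalgebras increase and have dense union. So we can choose nonzero functions $f_n\in C(Y_n)$ such that the sequence $(f_n)_{n\geq0}$ is dense in $C(Y)$.

We will define algebra norms $\|\cdot\|_n$ on $C(Y_n)$ that satisfy (a), each extending the previous one. Begin with
\[
\|f\|_0=\|f\|_\infty+\tfrac12(L-1)\,|f(0)-f(1)|.
\]
Then $\|1\|_0=1$, and the characteristic function of $\{0\}$ has norm $(L+1)/2$.

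Suppose that $\|\cdot\|_n$ has been defined. Choose $r\in C(Y_n)$ with $r^k=f_n/\|f_n\|_n$, and define $u\in C(Y_{n+1})$ by $u(y,\omega)=\omega r(y)$. For $F\in C(Y_{n+1})$, set
\[
\|F\|_{n+1}=\inf\Bigl\{\sum_{j=0}^{k-1}\|a_j\|_n+L\|c\|_\infty:\ F=\sum_{j=0}^{k-1}a_ju^j+c\Bigr\},
\]
where $a_j\in C(Y_n)$ and $c\in C(Y_{n+1})$. Since $\|u\|_\infty\leq1$ and $L\geq1$, this is a norm satisfying (a).

To check that it is submultiplicative, take representations $F=\sum a_ju^j+c$ and $F'=\sum a_j'u^j+c'$, and set $\alpha=\sum\|a_j\|_n$ and $\alpha'=\sum\|a_j'\|_n$. The function $u^k$ lies in $C(Y_n)$, and $\|u^k\|_n=1$. Multiplying out therefore gives $FF'=\sum_{j=0}^{k-1}a_j''u^j+c''$ with
\[
\sum_{j=0}^{k-1}\|a_j''\|_n\leq\alpha\alpha',\qquad
\|c''\|_\infty\leq\alpha\|c'\|_\infty+\alpha'\|c\|_\infty+\|c\|_\infty\|c'\|_\infty.
\]
Hence $\|FF'\|_{n+1}\leq(\alpha+L\|c\|_\infty)(\alpha'+L\|c'\|_\infty)$, as required.

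Let $T:C(Y_{n+1})\to C(Y_n)$ be averaging over the last coordinate. If $F=\sum a_ju^j+c$ lies in $C(Y_n)$, then $F=TF=a_0+Tc$, so $\|F\|_n\leq\|a_0\|_n+L\|c\|_\infty$. It follows that $\|F\|_{n+1}=\|F\|_n$. This completes the inductive step. Note that $\|u\|_{n+1}\leq1$, so $g_n=\|f_n\|_n^{1/k}u$ satisfies $g_n^k=f_n$ and $\|g_n\|_{n+1}^k\leq\|f_n\|_n$.

By (a), the resulting norm on $\bigcup_nC(Y_n)$ extends continuously to an algebra norm $\|\cdot\|$ on $C(Y)$ satisfying (a) and (b). To prove (c), let $f\neq0$, and choose a subsequence with $f_{n_i}\to f$. By Lemma~\ref{perturb} there are $k$-th roots $h_i$ of $f$ with $\|h_i-g_{n_i}\|_\infty\to0$. Then (a) gives $\limsup_i\|h_i\|^k\leq\|f\|$, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
For each $L\in\N$, let $X_L$ be a Cantor set, and let $\|\cdot\|_{(L)}$ be the norm on $C(X_L)$ given by Lemma~\ref{renorm}. Let $X$ be the one-point compactification of the disjoint union of the sets $X_L$. Then $X$ is compact, metrizable, and totally disconnected and has no isolated points, so it is a Cantor set. Define
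\[
A=\bigl\{f\in C(X):\ \bigl\|f|X_L-f(\infty)\bigr\|_{(L)}\to0\text{ as }L\to\infty\bigr\},
\]
with norm $|f(\infty)|+\sup_L\|f|X_L-f(\infty)\|_{(L)}$. This is the unitization of the $c_0$-sum of the algebras $(C(X_L),\|\cdot\|_{(L)})$, and it is a separable Banach function algebra on $X$.

A character of $A$ that vanishes on every summand is evaluation at $\infty$. A character that does not vanish on the summand $C(X_L)$ is evaluation at a point of $X_L$. So $A$ is natural. By Lemma~\ref{renorm}(b), the idempotents of $A$ are unbounded in norm. The open mapping theorem then shows that $A\neq C(X)$.

Finally, let $f\in A$, and set $\lambda=f(\infty)$. If $\lambda=0$, take on each $X_L$ the root given by Lemma~\ref{renorm}(c). The norms of these roots tend to $0$, so they define a $k$-th root of $f$ in $A$. If $\lambda\neq0$, fix $\zeta\in\C$ with $\zeta^k=\lambda$. For large $L$ the binomial series gives a root $\zeta(f/\lambda)^{1/k}$ of $f$ on $X_L$, and its distance from $\zeta$ in the norm $\|\cdot\|_{(L)}$ tends to $0$. On the finitely many remaining sets $X_L$, take any continuous roots. Again we obtain a $k$-th root of $f$ in $A$.
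\end{proof}

\end{document}
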